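\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=90pt]{geometry}
\usepackage{amssymb,hyperref}
\newcommand{\C}{\mathbb C}\newcommand{\D}{\mathbb D}\newcommand{\B}{\mathbb B}
\newcommand{\PP}{\mathbb P}\newcommand{\cH}{\mathcal H}\newcommand{\eps}{\varepsilon}
\newcommand{\Bif}{\mathrm{Bif}}\newcommand{\Max}{\mathrm{Bif}_{\max}}
\DeclareMathOperator{\Crit}{Crit}\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{conjecture}[lemma]{Conjecture}
\newtheorem{main}{Theorem}\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}\newtheorem{definition}[lemma]{Definition}
\begin{document}
\title[Robust maximal bifurcations on $\PP^2$]{Endomorphisms of $\PP^2$: the dimension threshold for robust maximal bifurcations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the dimension above which every bifurcation of a holomorphic endomorphism of $\PP^2$ can be made both robust and maximal. Suppose that a map of degree $d\ge2$ lies in the bifurcation locus and that its small Julia set has upper dimension greater than $2$, as happens when it contains a repeller of Hausdorff dimension greater than $2$. Then the map lies in the closure of the interior of the support of the bifurcation measure. The statement fails at dimension $2$, and in every degree the bifurcation current and the bifurcation measure have different supports.

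The proof uses a covering criterion, similar to that for stable intersections of Cantor sets, in a finite-dimensional family, where no local perturbations are available.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\cH$ be the space of holomorphic endomorphisms of $\PP^2$ of a fixed degree $d\ge2$. For $f\in\cH$, let $\mu_f$ be the measure of maximal entropy, $J_f$ its support, and $L(f)$ the sum of its Lyapunov exponents. The bifurcation theory of $\cH$ is organized around the sets
\[
\Bif:=\supp dd^cL,\qquad \Max:=\supp\,(dd^cL)^m,\qquad m:=\dim\cH-8 .
\]
The first is the closure of the set of maps for which a postcritical curve passes through a repelling cycle in $J_f$ \cite{BBD}. The second is the lift to $\cH$ of the support of the bifurcation measure \cite{BB} on the moduli space, which has dimension $m$. In contrast with dimension one, both sets have interior points \cite{Du1,GTV}. This leaves two problems: to decide how prevalent robust bifurcations are \cite[\S1, \S5.3]{Du1}, and to understand what distinguishes $\Max$ from $\Bif$ (see \cite{Du2,GTV}).

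A repeller of box dimension less than $2$ is missed by almost every translate of a complex curve. Above this value, the theory of Cantor sets \cite{MY,NZ} suggests that intersections can be made stable. We measure dimension by
\[
D(f):=\sup_\nu \frac{h_\nu(f)}{\chi_1(\nu)},
\]
where $\nu$ runs over the ergodic measures on $J_f$ with Lyapunov exponents $0<\chi_1\le\chi_2$. We call $D(f)$ the \emph{upper dimension} of $J_f$. It is at least the upper box dimension of any repeller in $J_f$ \cite{FS}.

\begin{main}\label{A}
Let $d\ge2$ and $f\in\Bif$. If $D(f)>2$, then $f$ lies in the closure of the interior of $\Max$.
\end{main}

So in the region $D>2$, the sets $\Bif$ and $\Max$ and the closures of their interiors all coincide. Since $\mu_f$ has entropy $2\log d$, this region contains every map with $\chi_1(\mu_f)<\log d$, and in particular the open set $\{L<2\log d\}$. That open set contains all Latt\`es maps, flexible or not, so \cite[Conjecture 5.7]{Du1} is a special case.

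Earlier constructions start from special maps. Bianchi and Taflin \cite{BT} found robust bifurcations within the Desboves family. Dujardin \cite{Du1} and Taflin \cite{Ta} obtained open subsets of $\Bif$ near polynomial products, using among other tools the blenders of Bonatti and D\'iaz \cite{BoD}. Biebler \cite{Bi} did so near Latt\`es maps of large degree. Astorg and Bianchi \cite{AB} proved that the two supports agree within families of skew products over a fixed base. Gauthier, Taflin and Vigny \cite{GTV} constructed an open subset of $\Max$; see \cite{GaT} for a recent extension. Results assuming only a dimension inequality, such as \cite{MY,MS}, perturb many small pieces of the dynamics independently, which is impossible in $\cH$.

Our threshold is modelled on the dimension constraint of Nassiri and Zareh Bidaki \cite{NZ}, and our proof has a parallel in their method, which extends that of Moreira and Yoccoz \cite{MY}. They obtain stable intersections from a covering condition for renormalization operators. An excess of dimension gives more returns than are needed, and the spare ones are used to produce a covering in the group of linear parts. Here the excess gives two returns through the critical set that lie over the same position. After renormalization they become two quadratic polynomials with independent parameters. We use one of them to generate approximate rotations, which spread the other into a covering.

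The constant $2$ cannot be improved.

\begin{main}\label{B}
For every $d\ge2$ one has $\Bif\neq\Max$. For $d=2$, the set $\Bif\setminus\Max$ contains a map $f$ with $D(f)=2$.
\end{main}

Our proof is two-dimensional, above all in Lemma \ref{fold}. The dimension count is the same for hypersurfaces in $\PP^k$, which suggests the following.

\begin{conjecture}
Theorem \ref{A} holds on $\PP^k$ for every $k\ge3$, with the same threshold $2$.
\end{conjecture}

\section{Preliminaries}

We use the following conventions.
\begin{itemize}
\item $\D_r$ is the disc of radius $r$ about $0$, $\D=\D_1$, and $\B=\D^2$ has coordinates $(z,w)$.
\item A point is \emph{postcritical} if it lies in $f^n(\Crit f)$ for some $n\ge1$.
\item A holomorphic function on a connected manifold is \emph{active} if it has a zero and is not identically zero. By Hurwitz's theorem, this persists under small perturbations.
\end{itemize}

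We rely on these known results.
\begin{itemize}
\item[(K1)] $\Bif$ is the closure of the set of \emph{Misiurewicz maps}, for which a repelling periodic point in $J_f$ is postcritical, but not persistently so \cite{BBD}. A repelling periodic point in $J_f$ stays in $J_f$ under perturbation \cite[\S2]{Du1}. Since $L$ is continuous, $\Bif$ minus any countable union of proper analytic sets is dense in $\Bif$.
\item[(K2)] Let $p_1,\dots,p_m\in J_f$ be repelling periodic points. Let $\{\Phi=0\}$ be a local hypersurface through the points $(f,p_i)$, contained in $\{(g,x):x\in g^n(\Crit g)\}$. If the common zero set of the functions $g\mapsto\Phi(g,p_i(g))$ has codimension $m$ at $f$, then $f\in\Max$ \cite[\S1]{GTV}.
\item[(K3)] Any $m$ eigenvalues, taken from distinct cycles of period at least $5$, are algebraically independent functions on $\cH$. The variety of maps with finitely many marked points in distinct cycles of given periods is irreducible, also when eigendirections are marked \cite{GoT}.
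\item[(K4)] Outside a proper algebraic set $\mathcal A\subset\cH$, the critical divisor is smooth and hence irreducible (by Bertini's theorem), it is not preperiodic \cite{GTV}, and the preimages of every point equidistribute to $\mu_f$ \cite[\S5.4]{DS}.
\end{itemize}

\begin{lemma}\label{gen}
Outside a countable union of proper algebraic subsets of $\cH$:
\begin{itemize}
\item[(a)] no periodic point is postcritical;
\item[(b)] at most $n+O(1)$ fixed points of $f^n$ share an eigenvalue of $Df^n$;
\item[(c)] the eigenvalues $\lambda,\lambda'$ of a repelling cycle satisfy $\lambda^i\neq\lambda'^j$ for distinct $i,j\ge1$.
\end{itemize}
Moreover, the functions $\varrho=\operatorname{tr}^2/\det$ of two distinct cycles of period at least $2$ are algebraically independent.
\end{lemma}

\begin{proof}
We use (K3). Item (a) follows from irreducibility, because the cycles of $(z^d,w^d)$ on the unit torus are not postcritical. Item (b) follows from independence. A persistent relation $\lambda^i=\lambda'^j$ would give $\lambda'^i=\lambda^j$ by irreducibility, and then $|\lambda|=1$. This proves (c).

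For the last claim, consider $(z^d+a,w^d+b)$ near a parameter $(a_0,b_0)$ where the two factors have superattracting cycles of the given periods. Pair each of these cycles with a repelling fixed point of the other factor. Locally the two functions $1/\varrho$ vanish exactly on $\{a=a_0\}$ and on $\{b=b_0\}$, so they are independent.
\end{proof}

Maps outside $\mathcal A$ and this countable union are called \emph{generic}. By (a), the non-persistence required in (K1) is automatic.

\begin{definition}[Supercritical Cantor set]
Let $\Omega\subset\cH\setminus\mathcal A$ be a ball. Consider a chart of $\PP^2$ containing $\overline\B$ and distinct inverse branches $g_0,\dots,g_k$ of one iterate of $f$, defined near $\overline\B$, all holomorphic in $f\in\Omega$. For a word $u$ write $g_u=g_{u_1}\circ\dots\circ g_{u_n}$. The limit set $E$ of the $g_i$ is a \emph{supercritical Cantor set over $\Omega$} if the following hold on $\Omega$.
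\begin{itemize}
\item[(C1)] Each $g_i$ contracts $\overline\B$ into $\B$, and $0\in J_f$.
\item[(C2)] $g_0(z,w)=(\alpha z,\beta w)$, where $|\beta|<|\alpha|$ and $\beta\ne\alpha^j$ for all $j$. The point $g_1(0)$ lies on neither axis.
\item[(C3)] On $\overline\B$, each $Dg_i$ maps the cone $|\dot w|\le|\dot z|$ strictly into itself.
\item[(C4)] $\sum_i\inf|dz(Dg_i(x)(1,s))|^2>1$, with infima over $x\in\overline\B$ and $|s|\le1$.
\item[(C5)] Let $\alpha_v$ be the leading eigenvalue of $g_v$ at its fixed point $q_v$. For some words $v_1,\dots,v_m$, the map $(\alpha_{v_1},\dots,\alpha_{v_m})$ is a submersion.
\end{itemize}
\end{definition}

The set $E$ lies in $J_f$. We identify its points with their itineraries, so that each is a holomorphic function of $f$. Put
\[
z_u=z\circ g_u,\qquad b_u=z_u(0),\qquad a_u=\partial_zz_u(0).
\]
The $g_i$ contract both points and slopes. The usual distortion argument therefore gives, on $\overline\B$ and locally uniformly in $f$,
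\begin{equation}\label{dist}
|\partial_zz_u|\asymp\|Dg_u\|\asymp|a_u|,\qquad |a_{uv}|\asymp|a_u||a_v|.
\end{equation}
With $\theta=\max(|\alpha|,|\beta/\alpha|)$, Taylor's formula then gives, uniformly in $u$,
\begin{equation}\label{lin}
z_{u0^n}=b_u+a_u\alpha^n\bigl(z+O(\theta^n)\bigr).
\end{equation}
The functions $\alpha_v^{-n}(z_{v^n}-z(q_v))$ converge to a submersion $\ell_v$ with $\ell_v\circ g_v=\alpha_v\ell_v$. Finally, the images of the cone along the itinerary of $x\in E$ shrink to a line spanned by $(1,s(x))$. This line field is continuous, holomorphic in $f$, and invariant under the $g_i$. In particular $s(0)=0$ and $s(g_0x)=(\beta/\alpha)s(x)$.

\section{Covering conditions}

\begin{definition}
A finite family of affine contractions $h_j$ of $\C$ satisfies the \emph{covering condition} if $\overline\D\subset\bigcup_jh_j(\D)$.
\end{definition}

This is the condition of \cite[\S3]{NZ} for the maps $h_j^{-1}$. The next lemma is the corresponding criterion for a Cantor set and a curve. Similar statements appear in \cite{BoD,Du1,Ta}.

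\begin{lemma}[Covering criterion]\label{crit}
Let $\{h_j\}$ satisfy the covering condition. Let $r\ge2$ be such that $h_j(\overline\D_r)\subset\D_r$ for all $j$, and let $K\subset\D$ be compact. There is $\delta>0$ with the following property. If holomorphic maps $G_j$ on $\D_r\times\D$ are $\delta$-close to $(\xi,w)\mapsto(h_j(\xi),w_j)$, with $w_j\in K$, then their limit set meets every holomorphic graph $\xi=\gamma(w)$, $w\in\D$, with $|\gamma|<\delta$.
\end{lemma}

\begin{proof}
Choose $\rho\in(0,1)$ so that each disc of radius $\rho$ centred in $\overline\D$ lies in some $h_j(\D)$. Let $\mathcal W$ be the set of graphs with values in such a disc. Given $\Gamma=\{\xi=\gamma(w)\}\in\mathcal W$, take the corresponding $j$. The equation $G_j(\xi,w)\in\Gamma$ is an $O(\delta)$ perturbation of $h_j(\xi)=\gamma(w_j)$, whose solution lies in $\D$. By Rouch\'e's theorem, $G_j^{-1}(\Gamma)$ contains a member of $\mathcal W$ when $\delta$ is small. By induction, $\Gamma$ meets a nested sequence of sets $G_{j_1}\circ\dots\circ G_{j_n}(\D_r\times\D)$. These shrink to a point of the limit set, since the $G_j$ uniformly contract the Kobayashi metric.
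\end{proof}

\subsection{Covering by two quadratic polynomials}
Fix $A_1,A_2\in\C^*$. For $B=(B_1,B_2)\in\C^2$ let $Q_i(\zeta)=A_i(\zeta-B_i)^2$. Both polynomials have critical value $0$.

\begin{lemma}\label{quad}
Suppose $|A_2|\ge|A_1|$. There are $\{h_j\}$ and $r$ as in Lemma \ref{crit}, and an integer $l$, with the following property. For every $\delta>0$ there are $\eps>0$, a bounded domain $\mathcal B\subset\C^2$, and a fixed point $p$ of $Q_1$, holomorphic in $B$ near $\overline{\mathcal B}$, with $1<|Q_1'(p)|<2$, such that in the coordinate $\xi=(\zeta-p)/\eps$:
\begin{itemize}
\item[(i)] for $B\in\overline{\mathcal B}$, each $h_j$ is $\delta$-close, near $\overline\D_r$, to an inverse branch of a composition of $Q_1$ and $Q_2$, holomorphic in $B$;
\item[(ii)] the point $Q_1^l(0)$ has $\xi=0$ for one $B\in\mathcal B$ and $|\xi|>2r$ for another.
\end{itemize}
\end{lemma}

\begin{proof}
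Let $\kappa^2=A_2/A_1$. For $\tau\in\C$ put
\[
p=\frac{\tau^2}{4A_1},\qquad B_1=p-\frac{\tau}{2A_1},\qquad B_2=p+\eps-\frac{\kappa\tau}{2A_2}.
\]
Then $Q_1(p)=Q_2(p+\eps)=p$. As $\eps\to0$, the maps $Q_1$ and $Q_2$ converge in the coordinate $\xi$ to $\tau\xi$ and $\kappa\tau(\xi-1)$. So $Q_1$ and $Q_2\circ Q_1^j$ have inverse branches converging to
\[
h_0(\xi)=\xi/\tau,\qquad h_j(\xi)=\tau^{-j}\bigl(1+\xi/(\kappa\tau)\bigr),\quad j\ge1 .
\]
Let $\tau_0$ be a point of the unit circle that is not a root of unity. For $\tau=\tau_0$, finitely many discs $h_1(\D),\dots,h_n(\D)$ cover the circle. Hence, for $\tau$ near $\tau_0$ with $|\tau|>1$, the maps $h_0,\dots,h_n$ are contractions satisfying the covering condition.

The polynomial $Q_1$ is conjugate to $\tau x+x^2$, so its critical orbit is not a normal family near $\tau_0$. By Montel's theorem there is $\tau_1$, as close to $\tau_0$ as we wish, with $Q_1^l(0)=p$ for some $l$. The critical orbit is then finite, which forces $|\tau_1|>1$. In particular the relation is not an identity in $\tau$. Take the family $\{h_j\}$ at $\tau_1$, and $r$ large. Given $\delta$, choose $\tau_2$ very close to $\tau_1$ with $Q_1^l(0)\neq p$, and then $\eps$ small. Let $\mathcal B$ be a thin neighbourhood of the arc of parameters $B$ given by $\tau\in[\tau_1,\tau_2]$.
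\end{proof}

\section{Proof of main theorems}

Theorem \ref{A} rests on three lemmas, which are proved in \S\ref{five}.

\begin{lemma}\label{exist}
If $f\in\Bif$ and $D(f)>2$, then every neighbourhood of $f$ contains a ball that meets $\Bif$ and carries a supercritical Cantor set.
\end{lemma}

In the next two lemmas, $E$ is a supercritical Cantor set over $\Omega$. An iterate $F=(F^1,F^2)$ of $f$, read in the chart, has a \emph{fold} at $y\in\B$ if $F(y)=0$, the local degree of $F$ at $y$ is $2$, and $\partial_wF^2(y)\ne0$.

\begin{lemma}\label{fold}
If $\Omega$ meets $\Bif$, then an iterate of some $f_0\in\Omega$ has a fold.
\end{lemma}

\begin{lemma}\label{coll}
Let $X\subset\Omega$ be a connected complex submanifold of codimension less than $m$ containing a generic map. Then $z(x)-z(x')$ is active on $X$ for some $x,x'\in E$.
\end{lemma}

\subsection{Proof of Theorem \ref{A}}
Let $\Omega$ be any ball that meets $\Bif$ and carries a supercritical Cantor set. We show that it contains a point of $\Max$ and a non-empty open subset of $\Bif$. The first claim, applied to smaller balls, gives $\Bif\cap\Omega\subset\Max$. With the second claim and Lemma \ref{exist}, this proves the theorem.

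\medskip\noindent\textbf{Step 1. Critical relations.}
Take $f_0$ and a fold $(F,y)$ from Lemma \ref{fold}, and shrink $\Omega$ around $f_0$. Use $(z,F^2)$ as coordinates near $y$. Then $F(z,w)=(z',w')$ is equivalent to
\begin{equation}\label{cross}
w=H(z,w'),\qquad z'=V(w')+A(z,w')\,(z-c(w'))^2,
\end{equation}
where $A\neq0$ and all functions are also holomorphic in $f$. The zero set of $\Phi(z,w)=z-V(w)$ is postcritical. Fix $n_0$ large and let $E_0=g_0^{n_0}(E)$. For $x\in E_0$ put $\phi_x(f)=\Phi(x(f))$. By Lemma \ref{gen}(a), $\phi_0$ is active on $\Omega$.

We need the following selection principle.
\begin{itemize}
\item[$(*)$] Let $\phi_x$ be active on a connected submanifold $X$ containing a generic map. Then there is $x'\in E_0$, whose itinerary contains every word, such that some open subset of $X\cap\{\phi_{x'}=0\}$ is a connected smooth hypersurface of $X$ containing a generic map.
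\end{itemize}
To prove it, take a disc in $X$ that contains a generic map and on which $\phi_x$ is active. The disc has only countably many non-generic points. For each of them, the set of $x'$ such that $\phi_{x'}$ vanishes there is nowhere dense in $E_0$, by Lemma \ref{uniq}(a) below. By Baire's theorem we can choose $x'$ near $x$, outside all these sets, with an itinerary containing every word. Then $\phi_{x'}$ is active on the disc and its zeros there are generic. Generic maps are dense in any component of $X\cap\{\phi_{x'}=0\}$ through such a zero, and $(*)$ follows.

\medskip\noindent\textbf{Step 2. A point of $\Max$.}
As in \cite{AB,GTV}, we add relations one at a time. Apply $(*)$ to $\Omega$ and $\phi_0$ to obtain $x_1$ and $X_1\subset\{\phi_{x_1}=0\}$. Suppose that $X_j$ is a connected submanifold of codimension $j<m$, open in $\{\phi_{x_1}=\dots=\phi_{x_j}=0\}$, containing a generic map. By Lemma \ref{coll}, some function $z(x)-z(x')$ is active on $X_j$.

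The itinerary of $x_1$ contains every word. So we can write $x_1=g_{u_n0^n}(x'_n)$, where $x'_n\to x'$ and $u_n$ begins with $0^{n_0}$. Put $x''_n=g_{u_n0^n}(x)$. Since $n_0$ is large, $d\Phi$ does not vanish on the image of the cone under $Dg_0^{n_0}$. Hence \eqref{lin} also holds for $\Phi\circ g_{u_n0^n}$. After division by a nowhere vanishing function, $\phi_{x''_n}-\phi_{x_1}$ therefore converges to $z(x)-z(x')$. So $\phi_{x''_n}$ is active on $X_j$ for large $n$, and $(*)$ gives $x_{j+1}$ and $X_{j+1}$.

We end with $m$ functions $\phi_{x_j}$ whose common zero set has codimension $m$ at some point. This persists when the $x_j$ are replaced by nearby periodic points. By (K2), $\Omega$ meets $\Max$.

\medskip\noindent\textbf{Step 3. Two folds over one position.}
By Lemma \ref{coll}, some function $z(x^1)-z(x^2)$ is active on $X_1$. So the pair $(\phi_{x_1},\,z(x^1)-z(x^2))$ has an isolated zero on some two-dimensional ball $\Pi\subset\Omega$. Let $u,u^1,u^2$ be long initial segments of the itineraries of $x_1,x^1,x^2$, and let $v^i$ be $u^i$ followed by many zeros. Let $y(f)$ be the critical point of $F$ whose image has the same $w$-coordinate as $g_u(0)$. Put
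\[
y_i=g_{v^i}(y(f)),\qquad F_i=g_u^{-1}\circ F\circ g_{v^i}^{-1},\qquad i=1,2 .
\]
The pair $(\phi_{g_u(0)},\,z(y_1)-z(y_2))$ is close to the previous one, so it has an isolated zero $f_*\in\Pi$.

At $f_*$, the iterate $F_i$ has a fold at $y_i$. Indeed, $Dg_{v^i}^{-1}$ sends the vertical direction to a nearly vertical one, by \eqref{lin}. Then $DF$ sends this direction to one bounded away from the horizontal, whereas $s(g_u(0))$ is small.

Write \eqref{cross} for $F_i$, with functions $H_i,A_i,c_i$. The two maps have the same curve of critical values, which we now denote by $z=V(w)$. Where $V(0)=0$ we have $c_i(0)=z(y_i)$. After shrinking $\Pi$,
\begin{equation}\label{iso}
f_*\text{ is the only zero of }\bigl(V(0),\,c_1(0)-c_2(0)\bigr)\text{ on }\overline\Pi .
\end{equation}

\medskip\noindent\textbf{Step 4. Renormalization.}
We rescale as in the construction of small Mandelbrot sets \cite{Mc}. Let $w_i=H_i(c_i(0),0)$, and for large $n$ put
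\[
R_i=g_0^{-n}\circ F_i,\quad \zeta=\alpha^{-n}z-\alpha^{-2n}V(\beta^nw),\quad B_i(f)=\alpha^{-n}c_i(0)-\alpha^{-2n}V(\beta^nw_i).
\]
Suppose that $R_i$ maps $(\zeta,w)$ to $(\tilde\zeta,\tilde w)$, and set $\eta=\alpha^{-n}(z-c_i(\beta^n\tilde w))$. By \eqref{cross}, the graph of $R_i$ is parametrized by $(\eta,\tilde w)$, for $\tilde w\in\D$ and $\alpha^n\eta$ small, and
\begin{equation}\label{ren}
\begin{gathered}
\tilde\zeta=A_i(z,\beta^n\tilde w)\,\eta^2,\qquad w=w_i+O\bigl(|\alpha|^n(1+|\eta|)\bigr),\\
\zeta=\eta+B_i+O\bigl(|\beta/\alpha|^n(1+|\eta|)\bigr).
\end{gathered}
\end{equation}
The third formula follows by inserting the second into the definition of $\zeta$.

Let $n\to\infty$ and $f\to f_*$, with $B(f)$ bounded. Points with bounded $\zeta$ and $w\in\D$ then lie in $\B$, because $z=c_i(0)+o(1)$. Write $A_i$ for the value of $A_i$ at the fold of $f_*$, and number the folds so that $|A_2|\ge|A_1|$. Rouch\'e's theorem and \eqref{ren} give the following.
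\begin{itemize}
\item[(R1)] Let $h$ be an inverse branch of $Q_i$ near a closed disc. Over that disc, $R_i$ has an inverse branch $(h(\zeta),w_i)+o(1)$.
\item[(R2)] The image under $R_i$ of a bounded graph $\zeta=\gamma(w)$ over $\D$ contains a graph $\zeta=Q_i(\gamma(w_i))+o(1)$ over $\D$.
\end{itemize}
Both constructions are holomorphic in $f$.

The parameter $B$ can be prescribed. The equation $B(f)=B$ reads
\[
\begin{aligned}
V(\beta^nw_1)&=\alpha^nc_1(0)-\alpha^{2n}B_1,\\
c_1(0)-c_2(0)&=\alpha^{-n}\bigl(V(\beta^nw_1)-V(\beta^nw_2)\bigr)+\alpha^n(B_1-B_2).
\end{aligned}
\]
For bounded $B$, this system converges uniformly to the one in \eqref{iso}. So for any bounded domain $\mathcal B$ and large $n$, the set $\{f\in\Pi:B(f)\in\mathcal B\}$ is non-empty, and it shrinks to $f_*$ as $n\to\infty$. Each of its components is mapped properly onto $\mathcal B$.

\medskip\noindent\textbf{Step 5. An open subset of $\Bif$.}
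Take $\{h_j\},r,l$ from Lemma \ref{quad}, and $\delta$ from Lemma \ref{crit} with $K=\{w_1(f_*),w_2(f_*)\}$. Take $\eps$ and $\mathcal B$ from Lemma \ref{quad} applied with $\delta/2$. For large $n$, let $\mathcal O\subset\Omega$ be a thin connected open neighbourhood of one of the components above, on which $B(f)\in\mathcal B$. By (R1), iterates of $f\in\mathcal O$ have inverse branches $G_j$ as in Lemma \ref{crit}. Their limit set $E'$ moves holomorphically over $\mathcal O$.

We check that $E'\subset J_f$ when $n$ is large. Every point of $\B$ has $\tilde\zeta=O(|\alpha|^{-n})$. By \eqref{ren}, it has an $R_1$-preimage in $\B$ with $|\zeta|\le C(1+|\tilde\zeta|^{1/2})$. Starting from $0$ and iterating, we find points of $J_f$ with $\zeta$ bounded independently of $n$. Hence every limit, as $n\to\infty$, of the sets $\zeta(J_f\cap\B)$ is non-empty. It is backward invariant under $Q_1$, again by \eqref{ren}. Since $Q_1$ is not conjugate to $\zeta^2$, the limit contains the Julia set of $Q_1$, and so contains $p$. Thus $J_f$ meets the domain of the $G_j$, which gives $E'\subset J_f$.

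The graph $\zeta=0$ is postcritical. Applying (R2) $l$ times, we obtain a postcritical graph $\xi=\gamma_f(w)$, holomorphic in $f\in\mathcal O$. By Lemma \ref{quad}(ii), $|\gamma_f|<\delta$ on a non-empty open set $\mathcal O'\subset\mathcal O$, and $|\gamma_f|>r$ for some other $f\in\mathcal O$.

Let $f\in\mathcal O'$. By Lemma \ref{crit}, the graph contains a point $x\in E'$. The function $\xi(x)-\gamma(w(x))$ vanishes at $f$, but not identically on $\mathcal O$. Approximating $x$ by periodic points and using Hurwitz's theorem, we see that $f$ is a limit of Misiurewicz maps. Hence $\mathcal O'\subset\Bif$. \qed

\subsection{Proof of Theorem \ref{B}}
Let $P$ be a polynomial with simple critical points in the bifurcation locus of polynomials of degree $d$. Fix distinct points $w_1=0,w_2,\dots,w_d$ of $\D_{1/2}$, and put
\[
f_0(z,w)=\Bigl(P(z-Rw),\ M\prod_j(w-w_j)\Bigr),\qquad U=\D_R\times\D .
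\]
Choose $R$ large, then small discs $\Delta_j$ about the $w_j$, and then $M$ large. Note that $P^{-1}(\D_R)$ has diameter $O(R^{1/d})$. For all $f$ near $f_0$ we obtain:
\begin{itemize}
\item $f^{-1}(\overline U)\subset\bigcup_jU_j$, where $U_j=Z_j\times\Delta_j\Subset U$ and the $Z_j$ are discs about $Rw_j$ at mutual distance greater than $2$;
\item if two points of $U_j$ satisfy $|z-z'|\le2R|w-w'|$, then their images satisfy $|z-z'|\le|w-w'|$, and $|w-w'|$ is at least doubled;
\item $\Crit f\cap U_j$ consists of $d-1$ graphs over $\Delta_j$ of slope less than $2R$.
\end{itemize}
Let $K_f=\bigcap_nf^{-n}(\overline U)$. If two points as in the second item lie in $K_f$, then their images lie in a common $U_i$, and the item applies again. So the two points coincide. Hence $\Crit f\cap K_f$ has at most $d(d-1)$ points, which is less than $m=3\binom{d+2}2-9$.

Let $\widehat T$ be the Green current of the family $\widehat f(f,x)=(f,f(x))$. For any smooth probability measure $\nu$ on $\PP^2$ we have $\widehat T^2=\lim d^{-2n}(\widehat f^n)^*\nu$. Indeed, $\nu-\omega_{FS}^2$ is $dd^c$ of a smooth $(1,1)$-form, whose pull-backs have local mass $O(d^n)$. Taking $\nu$ supported in $U$, we see that near $f_0$ the current $\widehat T^2$ is supported in $\{(f,x):x\in K_f\}$.

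By \cite[\S1]{GTV}, $(dd^cL)^m$ is, up to a constant, the direct image of the product of the $m$ copies of $\widehat T^2$ on the $m$-fold fibre power of the critical set. Near $f_0$, this product is supported on the diagonals, by the count above. It gives them no mass, because $\widehat T$ has continuous potentials. So $f_0\notin\Max$.

The set $J_{f_0}$ is closed and backward invariant. Therefore it meets the line $w=0$ inside $U$, and it contains $J_P\times\{0\}$. The same holds for nearby polynomials. Among them are some with a critical point mapped to a repelling cycle, and these give Misiurewicz maps. Thus $f_0\in\Bif$.

For $d=2$, we can choose $P$ with hyperbolic sets of dimension arbitrarily close to $2$ \cite{Sh}. These sets carry ergodic measures whose ratio of entropy to exponent is arbitrarily close to $2$, so $D(f_0)\ge2$. Theorem \ref{A} gives $D(f_0)\le2$. \qed

\section{Supercritical Cantor sets}\label{five}

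It remains to prove Lemmas \ref{exist}, \ref{fold} and \ref{coll}. We first record that a supercritical Cantor set satisfies no analytic relation.

\begin{lemma}\label{uniq}
Fix $f\in\Omega$.
\begin{itemize}
\item[(a)] No non-empty open subset of $E$ lies in an analytic curve.
\item[(b)] If $s\not\equiv0$ on $E$, no non-zero polynomial vanishes on $\{(x,s(x)):x\in E\}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Otherwise some $g_u(E)$ lies in a smooth curve, and hence so does $E$. That curve contains the points $g_0^n(g_1(0))$. So near $0$ it is a graph $w=cz^j+\cdots$ with $c\ne0$, and $(\beta/\alpha^j)^n$ has a non-zero limit. This contradicts (C2).

(b) Take such a polynomial, without repeated factors. By (a), it depends on $s$, and its leading coefficient and discriminant in $s$ are non-zero at some point of $E$. Near that point, $s$ is the restriction of a holomorphic function. By invariance, the same holds near $0$. By (a), the extension satisfies $s(\alpha z,\beta w)=(\beta/\alpha)s(z,w)$. By (C2), no monomial satisfies this equation. So $s$ vanishes near $0$, and hence on $E$.
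\end{proof}

\subsection*{Construction of the Cantor set}

\begin{proof}[Proof of Lemma \ref{exist}]
\textbf{Step 1.} Take $\nu$ with $h_\nu>2\chi_1>0$. We first find, in some chart, a ball $W$ meeting $J_f$ and $k$ distinct inverse branches $g_i:\overline W\to W$ of one iterate, together with numbers $\sigma_-<\sigma_+<1$, such that
\[
k\sigma_-^2>1,\qquad \sigma_+^2<\sigma_-,\qquad \|Dg_i\|<\sigma_+ ,
\]
and moreover:
\begin{itemize}
\item[(i)] if $\chi_1<\chi_2$, the $Dg_i$ map a fixed cone strictly into itself, and $|Dg_i\,e|>\sigma_-$ for unit vectors $e$ in it;
\item[(ii)] if $\chi_1=\chi_2$, then $|Dg_i\,e|>\sigma_-$ for all unit vectors $e$.
\end{itemize}

This is Katok's argument \cite{Ka}. Fix a small $\eps>0$. The exponents are finite, so $\log|\det Df|$ is integrable and Pesin theory applies as in \cite{BrD}. Along almost every backward orbit, the inverse branches of $f^n$ are defined on a common ball and contract it exponentially. In Lyapunov frames, their differentials on this ball are products of $n$ matrices. In case (i), each matrix is $\eps$-close to a diagonal one with entries of moduli $e^{-\chi_1},e^{-\chi_2}$. In case (ii), each has both singular values $\eps$-close to $e^{-\chi_1}$.

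Choose a set $Y$ of backward orbits, of measure $y>0$, on which these estimates and the Brin--Katok bound for Bowen balls are uniform. We may assume that on $Y$ the frames are almost constant and the base points are very close to the centre of a small ball $W$. For infinitely many $n$, the orbits in $Y$ that return to $Y$ at time $n$ have measure at least $y^2/2$. Their branches map $\overline W$ into $W$. Each image lies in a Bowen ball of measure at most $e^{-n(h_\nu-\eps)}$, so there are at least $\frac12y^2e^{n(h_\nu-\eps)}$ such branches. They have the required properties, with $\sigma_\pm=e^{-n(\chi_1\mp O(\eps))}$.

\smallskip\noindent\textbf{Step 2.} These properties persist under perturbation. We move $f$ slightly within $\Bif$ so that some composition $g_*$ has eigenvalues of different moduli at its fixed point. In case (i) this is automatic. In case (ii), take two cycles of the system. By Lemma \ref{gen} and (K1), there is a nearby Misiurewicz map at which their functions $\varrho$ have independent differentials. Its critical relation defines a local hypersurface contained in $\Bif$. On it, one of the two functions is non-constant and so takes a non-real value. The corresponding eigenvalues then have different moduli.

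Move $f$ again within $\Bif$ to make it generic. In case (ii), the uniform Bernoulli measure of the system still satisfies $h>2\chi_1$. If its exponents differ, we repeat Step 1 with this measure and are in case (i). So in case (ii) we may assume that they are equal.

Passing to a power of the system, assume that $g_*$ is one of the $g_i$. By Lemma \ref{gen}(c), it takes the form $(\alpha_*z,\beta_*w)$, $|\beta_*|<|\alpha_*|$, in a chart $\D_2^2\subset W$ depending holomorphically on the map. Consider words $u$ made of a fixed high power of $g_*$ followed by $n$ arbitrary letters. Put $e=(1,0)$ and $a_u=dz(Dg_u(0)e)$.

\smallskip\noindent\textbf{Step 3.} We claim that there is $c>0$ such that, for every small $\delta>0$ and large $n$, some set $\mathcal U$ of words of equal length satisfies
\begin{equation}\label{many}
\sum_{u\in\mathcal U}|a_u|^2\ge e^{cn},\qquad \sup_{\B}\|Dg_u\|\le e^{5\delta n}|a_u|\quad(u\in\mathcal U).
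\end{equation}
In case (i), all the words above will do, by the cone condition and bounded distortion.

In case (ii), the inequality $\sigma_+^2<\sigma_-$ and a telescoping product give
\[
Dg_u(0)^{-1}Dg_u(x)=I+O(|x|),
\]
uniformly in $u$. Since the exponents are equal, $Dg_u(0)$ has condition number at most $e^{\delta n}$ for at least half of the words. Call such a word \emph{steep} if $Dg_u(0)e$ makes an angle less than $e^{-2\delta n}$ with the vertical. If at least half of these words are not steep, they satisfy \eqref{many}.

Otherwise, use all products $uu'$ of two steep words. Since $g_{u'}(0)$ is close to $0$, we have $Dg_{uu'}(0)e=Dg_u(0)e'$ with $e'$ at a definite angle from $e$. This vector makes an angle $\gtrsim e^{-\delta n}$ with $Dg_u(0)e$, and hence with the vertical. Again \eqref{many} follows.

\smallskip\noindent\textbf{Step 4.} Let $j=\lceil C\delta n\rceil$, with $C$ large in terms of $g_*$. By \eqref{many} and Cauchy's estimates, for $u\in\mathcal U$,
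\[
D(g_*^j\circ g_u\circ g_*^j)=\alpha_*^{2j}a_u\bigl(\operatorname{diag}(1,0)+o(1)\bigr)\quad\text{on }\overline\B .
\]
For small $\delta$ and large $n$, these maps satisfy (C1), (C3) and (C4). Add to them, as $g_0$, the power of $g_*$ of the same length.

It remains to provide $g_1$. The point $0$ is not postcritical, and $\mu_f$ gives no mass to curves. By (K4), there is an inverse branch $g$ near $0$, of order a multiple of that of $g_*$, with $g(0)\in\B$ off the axes. If $Dg(0)e$ is vertical, replace $g$ by $g\circ g_*^i\circ g$ with $i$ large, for which it is not. We fix $g$ before $n$. Composing it on both sides with high powers of $g_*$ gives a branch $g_1$ of the right length satisfying (C1) and (C3). With Lemma \ref{gen}(c), this gives (C2).

All these conditions are open. By (K3) and (K1), a last small move within $\Bif$ gives (C5).
\end{proof}

\subsection*{Existence of a fold}

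\begin{proof}[Proof of Lemma \ref{fold}]
By (K1), we may shrink $\Omega$ so that $s\equiv0$ on $E$ holds either for all $f\in\Omega$ or for none.

\smallskip\noindent\textbf{Step 1.} Take a Misiurewicz map in $\Omega$, with postcritical repelling point $p$. By (K4), $0$ has a preimage near $p$. Follow this preimage over a small disc of parameters on which the critical relation does not persist, after a ramified base change if necessary. Its backward iterates converge uniformly to $p$. By Hurwitz's theorem, $0$ is postcritical for some $f_1\in\Omega$.

Choose a critical point $c$ of $f_1$ such that $f_1^n(c)=0$ and $f_1^{n-1}$ is locally invertible at $f_1(c)$. By (K4), $c=f_1^l(y)$ for some $y\in\B$. Put $F=f^{n+l}$, and let $S$ be an irreducible component at $(f_1,y)$ of $\{(f,x):f^l(x)\in\Crit f\}$. The critical curve is reduced, irreducible and not periodic. So $F$ has local degree $2$ on $S$, outside the zeros of a holomorphic function $\Delta\not\equiv0$ on $S$.

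\smallskip\noindent\textbf{Step 2.} We arrange that $\partial_wF\not\equiv0$ on $S$. Let $g$ be the identity, or an inverse branch of an iterate of $f_1$ defined near $0$ with values in $\B$. Let $u$ be a word with $g_u(\overline\B)$ in the domain of $g$. We are free to replace $y$ by $g(g_u(y))$, and $F$ by $F\circ(g\circ g_u)^{-1}$.

Suppose that no such replacement works. Then the forms $d(z\circ g\circ g_u)$ and $d(z\circ g_u)$ both vanish on $\ker DF$ wherever $\Delta\ne0$ on $S$. Hence $\partial_w(z\circ g)$ vanishes at $g_u(x)$ for all $(f,x)\in S$. These points accumulate on a neighbourhood of $0$ in $E$. By Lemma \ref{uniq}(a), $g$ preserves the vertical foliation for all $f$ near $f_1$.

Apply this to $g_v$ and to a branch of $F^{-1}\circ g_v$, where $g_v(0)$ is near $0$ and is not a critical value of $F$. It follows that $F^1$ depends only on $z$. Also $\partial_wF^2(y)=0$ at $f_1$. For generic $f$ near $f_1$, the point $0$ therefore has two regular $F$-preimages with the same $z$-coordinate. The corresponding branches, composed with a high power of $g_0$, are two self-maps of $\B$ whose first components are the same function of $z$. Their compositions of length $i$ give $2^i$ fixed points of an iterate of order $O(i)$, all sharing an eigenvalue. This contradicts Lemma \ref{gen}(b).

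\smallskip\noindent\textbf{Step 3.} On $S\times\C$ put
\[
\Theta(f,x,s)=\Delta\cdot(\partial_wF^2-s\,\partial_wF^1).
\]
By Step 2, $\Theta\not\equiv0$. In the case where $s\equiv0$ on $E$, we omit the term in $s$. We still have $\Theta\not\equiv0$. Otherwise the image of $DF$ would be horizontal along $S$, so $F^2$ would vanish on the fibre of $S$ over $f_1$. The irreducible curve $f_1^n(\Crit f_1)$ would then contain a germ of the $z$-axis. It would be periodic, contrary to (K4).

It suffices to find $(f,x)\in S$ and a word $u$ with
\begin{equation}\label{goal}
F(x)=g_u(0),\qquad \Theta\bigl(f,x,s(g_u(0))\bigr)\ne0 ,
\end{equation}
because $g_u^{-1}\circ F$ then has a fold at $x$. Suppose that there are none.

Restrict to a general line of parameters through $f_1$, with coordinate $t$. Let $S'$ be a component of $S$ over this line, on which $\Theta\not\equiv0$. By Lemma \ref{gen}(a), the germ $\Psi:S'\to\C^2$, $\Psi(t,x)=F(x)$, has an isolated zero. So it is a finite branched covering. The product $P(z,w,s)$ of the values of $\Theta(\cdot,s)$ on the fibre $\Psi^{-1}(z,w)$ is a non-zero holomorphic function, polynomial in $s$.

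Fix a word $u$, and let $(z_t,w_t)$ and $s_t$ be the position and slope of $g_u(0)$. For large $j$, the equation $\Psi(t,x)=g_0^j(g_u(0))$ has a solution. By the \L ojasiewicz inequality, its parameter $t=t_j$ tends to $0$ exponentially fast. Since \eqref{goal} fails,
\[
P\bigl(\alpha_t^jz_t,\ \beta_t^jw_t,\ (\beta_t/\alpha_t)^js_t\bigr)=0\qquad\text{at }t=t_j .
\]
Here $(\alpha_{t_j}/\alpha_0)^j\to1$ and $(\beta_{t_j}/\beta_0)^j\to1$, the subscript $0$ referring to $t=0$. After normalization, a subsequence of the functions $P(\alpha_0^jz,\beta_0^jw,(\beta_0/\alpha_0)^js)$ converges locally uniformly to a non-zero polynomial, formed by the monomials that decay most slowly. This polynomial is independent of $u$, and at $f_1$ it vanishes at all the points $(g_u(0),s(g_u(0)))$. This contradicts Lemma \ref{uniq}.
\end{proof}

\subsection*{Collisions in the projection}
We now use the excess of dimension (C4).

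\begin{lemma}\label{near}
Let $f\in\Omega$ be generic. For every $\eps>0$ there are words $u,v$ with
\[
|a_v/a_u-1|<\eps,\qquad 0<|b_v-b_u|<\eps|a_u| .
\]
\end{lemma}

\begin{proof}
By (C4), $\sum_{|u|=n}|a_u|^2\ge e^{cn}$ for some $c>0$. The numbers $|a_u|$ lie in $O(n)$ dyadic ranges. So for some $\rho\ge e^{-O(n)}$, at least $\rho^{-2}e^{cn}/O(n)$ words have $|a_u|\in[\rho,2\rho]$. For these words, the functions $(z_u-b_u)/\rho$ lie in a fixed compact family, by \eqref{dist}. The points $b_u$ lie in $O(\eps^{-2}\rho^{-2})$ discs of radius $\eps\rho$. Hence, for large $n$, there is a set $\mathcal U$ of at least $e^{cn/2}$ words whose functions $z_u$ are $O(\eps\rho)$-close to each other.

Take $j=O(n)$ with $\theta^j\le\eps\rho$. By \eqref{lin}, for $u,v\in\mathcal U$ and any word $\omega$, the words $u'=\omega0^ju$ and $v'=\omega0^jv$ satisfy
\[
\sup_\B|z_{u'}-z_{v'}|\lesssim\eps|a_{u'}| .
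\]
These differences cannot all vanish identically. Otherwise, taking $\omega=(0^ju)^i$ and letting $i\to\infty$, we would get $\ell_{0^ju}\circ g_{0^jv}=\alpha_{0^ju}\ell_{0^ju}$ for all $v\in\mathcal U$. Exponentially many fixed points of an iterate of order $O(n)$ would then share an eigenvalue, contrary to Lemma \ref{gen}(b).

So fix $u',v'$ with $\psi=z_{v'}-z_{u'}\not\equiv0$. By Cauchy's estimates, $\|d\psi\|\lesssim\eps|a_{u'}|$ on the convex hull of $\bigcup g_i(\B)$. By Lemma \ref{uniq}(a), there is a shortest word $\sigma$, possibly empty, with $\psi(g_\sigma(0))\ne0$. If $\sigma$ is not empty, deleting its last letter gives a zero of $\psi$ within $O(|a_\sigma|)$ of $g_\sigma(0)$. In both cases, the words $u'\sigma$ and $v'\sigma$ satisfy the required inequalities with $O(\eps)$ in place of $\eps$.
\end{proof}

The last proof is in the spirit of Sullivan's theorem that structurally stable non-rigid M\"obius groups are discrete \cite{Su}. The passage from close pairs to long progressions is taken from \cite{FHOR}.

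\begin{proof}[Proof of Lemma \ref{coll}]
Suppose that no difference $z(x)-z(x')$ is active on $X$. Fix a generic $f\in X$ and a nearby $f'\in X$, and denote values at $f'$ by primes. Then $h(z(x))=z(x)'$ defines a bijection $z(E)\to z(E)'$. For a triple in $E$ with $z(x_3)\ne z(x_1)$, the ratio
\[
\frac{z(x_2)-z(x_1)}{z(x_3)-z(x_1)}
\]
is holomorphic on $X$, and is either constant or omits $0$ and $1$. By Schottky's theorem, ratios of modulus $\asymp1$ at $f$ have modulus $\asymp1$ at $f'$. Likewise, ratios tending to $0$ at $f$ tend to $0$ at $f'$.

\smallskip\noindent\textbf{Step 1.} We show that
\begin{equation}\label{snow}
|h(a)-h(b)|\asymp|a-b|^\kappa\quad\text{on }z(E),\qquad \kappa=\frac{\log|\alpha'|}{\log|\alpha|}.
\end{equation}
Lemma \ref{near} gives a sequence of pairs $(u,v)$ with $r:=a_v/a_u\to1$ and $0\ne\tau:=(b_v-b_u)/a_u\to0$. Choose $n\to\infty$ with $|\tau|\asymp|\alpha|^n$. By \eqref{lin}, at both parameters and as $j\to\infty$,
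\begin{equation}\label{pair}
\frac{z_{u0^j}-b_u}{a_u\alpha^j}=z+o(1),\qquad \frac{z_{v0^j}-b_u}{a_u\alpha^j}=\tau\alpha^{-j}+r\,(z+o(1)).
\end{equation}
Let $y=g_1(0)$, so that $z(y)\ne0$. The triple $g_u(0),g_v(0),g_{u0^n}(y)$ shows that $|\tau'|\asymp|\alpha'|^n$. With $j=\lfloor n/2\rfloor$, the triple $g_{u0^j}(y),g_{v0^j}(y),g_u(0)$ then shows that $r'\to1$.

Now let $x_1,x_2\in E$ satisfy $|z(x_1)-z(x_2)|\asymp|\alpha|^i$, and take $j=n-i$. The triple $g_{u0^j}(x_1),g_{v0^j}(x_1),g_{u0^j}(x_2)$ gives $|z(x_1)'-z(x_2)'|\asymp|\alpha'|^i$ in the limit. The constants do not depend on $x_1,x_2$, so \eqref{snow} holds.

\smallskip\noindent\textbf{Step 2.} We show that $\kappa\le1$. For every $N$ there are $\delta>0$ and $t_0,\dots,t_N\in\C$, with $|\alpha|\delta\le|t_i|\le\delta$ for $i\ge1$, such that each sum $t_0+\sum_{i\in I}t_i$, $I\subset\{1,\dots,N\}$, is at distance less than $\delta$ from $z(E)$.

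This is clear for $N=0$. For the inductive step, take a pair $(u,v)$ far along the sequence, and $j$ with $|\alpha|\delta\le|\tau\alpha^{-j}|\le\delta$. Apply $g_{u0^j}$ and $g_{v0^j}$ to the $2^N$ points of $E$ already found. By \eqref{pair}, this gives the configuration for $N+1$, at scale $|a_u\alpha^j|\delta$.

Among $4N$ such numbers $t_i$, some $N$ lie in one quadrant. Their partial sums give a chain in $z(E)$ with $N$ steps of length at most $3\delta$, whose ends are at distance $\gtrsim N\delta$ for large $N$. By \eqref{snow} and the triangle inequality, $N^\kappa\lesssim N$. Hence $\kappa\le1$.

\smallskip\noindent\textbf{Step 3.} The exponent $\kappa$ is pluriharmonic in $f'$ and equals $1$ at $f$. By the maximum principle $\kappa\equiv1$, so $h$ is bi-Lipschitz. For any word $v$, Lemma \ref{uniq}(a) gives $x\in E$ with $\ell_v(x)\ne0$, and then
\[
z(g_v^n(x))-z(q_v)\sim\alpha_v^n\,\ell_v(x).
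\]
It follows that $|\alpha_v|$, and hence $\alpha_v$, is constant on $X$. By (C5), $X$ has codimension at least $m$, a contradiction.
\end{proof}

\end{document}
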